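\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pp}{\mathbb P}
\let\ra\rightarrow
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\newtheorem*{theo*}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Highly connected manifolds and rationally connected varieties]
{Every highly connected manifold of signature zero is rationally
homotopy equivalent to the real locus of a rationally connected variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed simply connected $n$-manifold of signature zero
whose rational cohomology vanishes in positive degrees up to $6\sqrt n$.
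We construct a smooth projective rationally connected real
variety~$X$ such that $X(\R)$ is simply connected and has the rational
homotopy type of~$Y$. Hence every Poincar\'e duality algebra with
hyperbolic middle form is, after rescaling the degrees, the cohomology
algebra of such a real locus. We also realize manifolds up to
diffeomorphism, among them all closed $r$-connected hypersurfaces
of~$\R^{n+1}$ with $n\geq14$ and $r\geq\sqrt{8n}$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By the work of Nash and Tognoli \cite{Nash,Tog}, each closed manifold
is the real locus~$X(\R)$ of a smooth projective real variety~$X$. Nash
asked whether, for a connected manifold, $X$ can be chosen rational.
The answer is negative, and the problem has become that of finding
which manifolds occur when $X$ is uniruled or, more restrictively,
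\emph{rationally connected}. The latter means that two general points
of~$X(\C)$ lie on a rational curve. This paper deals with that problem
in high dimensions.

In low dimensions the restrictions are severe. Comessatti showed that
an orientable real component of a rational surface is a sphere or a
torus~\cite{Com}. For threefolds one has the following.

\begin{theo*}[Koll\'ar \hbox{\cite[Th.~6.6]{Ko}}]
Suppose that $X$ is a uniruled threefold with orientable real locus.
Up to connected summands $\pp^3(\R)$ and $S^1\times S^2$, and up to
finitely many exceptions, each component of~$X(\R)$ is Seifert fibered,
or is a connected sum of lens spaces, or has a covering of degree at
most~$2$ that is a torus bundle.
\end{theo*}

Huisman and Mangolte proved that all orientable Seifert fibered
manifolds and all connected sums of lens spaces do occur as real
components of uniruled threefolds \cite{HM1,HM2}. See \cite{CM,MW} for
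further restrictions and \cite{Man} for a survey. In higher dimensions
the basic obstruction comes from symplectic geometry.

\begin{theo*}[Viterbo, Eliashberg; see \cite{Kh}]
No real component of a smooth projective uniruled variety of dimension
at least~$3$ carries a metric of negative sectional curvature.
\end{theo*}

This says nothing about simply connected manifolds. The usual examples
of those come from homogeneous spaces, quadric bundles and blow-ups,
which produce special cohomology rings, or from Fano manifolds, which
are bounded in each dimension. The approximation theorems, including
the recent optimal one of Banecki~\cite{Ban}, reach all manifolds but
do not control the birational type. One might therefore suspect that
rational connectedness imposes strong conditions on the cup products
or Massey products of the real locus. We show that, for highly
connected manifolds of signature zero, it imposes none over~$\Q$.

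\begin{thm}\label{thmain}
Let $Y$ be a closed simply connected manifold of dimension~$n\geq2$ and
of signature zero. Suppose that $H^i(Y;\Q)=0$ for $0<i\leq6\sqrt n$.
Then there is a smooth projective rationally connected real
variety~$X$ of dimension~$n$ such that $X(\R)$ is simply connected and
admits a rational homotopy equivalence $X(\R)\ra Y$.
\end{thm}

The signature condition is void unless $4$ divides~$n$. The
connectivity condition can be weakened to the vanishing of the
fundamental class in a Postnikov section (Theorem~\ref{thpost}). Since
real loci are Lagrangian, all these rational homotopy types are also
realized by Lagrangian submanifolds of rationally connected varieties.

Let $A$ be a graded commutative Poincar\'e duality algebra over~$\Q$,
with $A^0=\Q$, of formal dimension~$d$. We call $A$ \emph{split} if $4$
does not divide~$d$, or if the quadratic form on~$A^{d/2}$ is
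hyperbolic.

\begin{cor}\label{coralg}
Let $A$ be a split Poincar\'e duality algebra of formal
dimension~$d\geq1$, and let $t>36d+1$ be odd. The algebra obtained
from~$A$ by multiplying all degrees by~$t$ is isomorphic to
$H^*(X(\R);\Q)$ for some smooth projective rationally connected real
variety~$X$.
\end{cor}

Both statements rest on a realization theorem up to diffeomorphism, in
which the fundamental group is arbitrary.

\begin{thm}\label{thdiff}
Let $n$, $e$, $r$ be positive integers with $\sqrt{8en}\leq r\leq n-3$.
Let $H\subset\R^{n+e}$ be a compact connected submanifold of
dimension~$n+1$ with trivial normal bundle and with boundary~$M$.
Suppose that the pair $(H,M)$ is $r$-connected. Then $M$ is
diffeomorphic to the real locus of a smooth projective rationally
connected real variety.
\end{thm}

\begin{cor}\label{corhyp}
Let $n\geq14$ and $r=\lceil\sqrt{8n}\,\rceil$. The following manifolds
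are real loci of smooth projective rationally connected varieties:
\begin{enumerate}
\item any closed $r$-connected hypersurface of~$\R^{n+1}$, and
\item the boundary of a smooth regular neighborhood of any compact
connected polyhedron in~$\R^{n+1}$ of dimension at most $n-r$.
\end{enumerate}
\end{cor}

We do not claim that our varieties are rational. Nor do we decide
whether every simply connected manifold is a real component of a
uniruled variety.

Our point of departure is the Werther fibration of~\cite{HM2}. Away
from its multiple fibers it has the equation $x_1^2+x_2^2=f(z)$, so
that a fiber is a circle, a point, or empty. We allow a fiber to
consist of several small spheres, which may appear, merge and separate
as $z$ varies. They surround the points of a spine of~$H$ that lie
over~$z$. A cluster of $\mu$ such spheres can be described by equations
of degree~$2\mu$ in the fiber variables. General position bounds~$\mu$
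in terms of the dimensions alone, however complicated the spine is.
Under our hypotheses the bound is small enough for the complex fibers
to be Fano.

The plan is as follows. Section~\ref{segp} bounds the multiplicities of
a generic projection of a polyhedron. In Section~\ref{serc} we complete
such a projection to a ramified covering of degree~$\mu$. This gives
the equations of low degree in Section~\ref{seeq}, and
Theorem~\ref{thdiff} in Section~\ref{seam}. In Section~\ref{serh} we
deduce Theorem~\ref{thmain} by surgery. Manifolds are of
class~$C^\infty$ throughout.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generic projections of polyhedra}\label{segp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $K$ be a finite simplicial complex of dimension at most~$k$, with
vertex set~$V$. Fix an integer $s\geq1$ and put
$$
b=k+s,\qquad \mu=\lfloor b/s\rfloor.
$$
A map $\pi\colon K\ra\R^b$ that is affine on simplices is determined by
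the point $y=(y_v)\in(\R^b)^V$, where $y_v=\pi(v)$. For a
simplex~$\tau$, let $A_\tau$ be the affine span of~$\pi(\tau)$. We say
that $\pi$ is \emph{generic} if it is injective on each simplex and if
\begin{equation}\label{eqtrans}
\codim\,(A_{\tau_1}\cap\dots\cap A_{\tau_j})=\sum_{i=1}^j(b-\dim\tau_i)
\end{equation}
whenever $\tau_1,\dots,\tau_j$ are distinct simplices having interior
points with a common image.

As the simplices may share vertices, the next lemma is not the usual
general position statement. In Gale dual form it is close to
Athanasiadis' description of very generic discriminantal arrangements,
conjectured by Bayer and Brandt \cite{Ath,BB}. We give a direct proof.

\begin{lem}\label{legen}
The map $\pi$ is generic for all $y$ in a dense open subset
of~$(\R^b)^V$.
\end{lem}

\begin{proof}
For distinct simplices $\tau_1,\dots,\tau_j$, let $E(y)$ be the space of
tuples $(\xi_1,\dots,\xi_j)$ of affine functions on~$\R^b$ such that
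$\sum\xi_i=0$ and $\xi_i(y_u)=0$ for every vertex~$u$ of~$\tau_i$. It is
the kernel of a linear map depending polynomially on~$y$. The
spaces~$E(y)$ therefore form a vector bundle over a nonempty Zariski
open set. Choose $y$ in these open sets for all collections of
simplices, and such that $\pi$ is injective on each simplex.

Suppose that $z$ is the image of an interior point of each~$\tau_i$.
Write $z=\sum_u\lambda_{iu}y_u$, where $(\lambda_{iu})_{u\in V}$ are the
barycentric coordinates of that point. Then \eqref{eqtrans} is
equivalent to $E(y)=0$. Let $\xi\in E(y)$, $v\in V$ and $a\in\R^b$.
Move $y_v$ to $y_v+ta$, keep the other vertices fixed, and extend $\xi$
to a smooth section $\xi(t)$ of~$E$ along this path. Differentiation at
$t=0$ gives $\sum_i\dot\xi_i=0$ and
$$
\dot\xi_i(y_u)+\delta_{uv}\,d\xi_i(a)=0
\quad\text{for each vertex $u$ of $\tau_i$}.
$$
Hence
$$
0=\sum_i\dot\xi_i(z)=\sum_{i,u}\lambda_{iu}\dot\xi_i(y_u)
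=-\sum_i\lambda_{iv}\,d\xi_i(a).
$$
As $a$ is arbitrary, $\sum_i\lambda_{iv}\xi_i$ is constant. It vanishes
at~$z$, so it is zero. Thus $E(y)$ is stable under componentwise
multiplication by each function $i\mapsto\lambda_{iv}$.

These functions separate the indices~$i$, because the $\tau_i$ are
distinct. Together with the constants they generate the algebra of all
functions on $\{1,\dots,j\}$. It follows that
$(0,\dots,\xi_i,\dots,0)\in E(y)$, that is, $\xi_i=0$ for all~$i$.
\end{proof}

Define the \emph{weight} of a simplex~$\tau$ by
$$
w(\tau)=\lfloor(b-\dim\tau)/s\rfloor\geq1.
$$
The \emph{carrier} of a point $p\in K$ is the simplex containing~$p$ in
its interior, and $w(p)$ denotes the weight of the carrier.

\begin{cor}\label{corw}
Let $\pi$ be generic, and let $p_1,\dots,p_j$ be distinct points of one
fiber of~$\pi$. Then $\sum w(p_i)\leq\mu$. If the carriers of all
the~$p_i$ contain a simplex~$\tau$, then $\sum w(p_i)\leq w(\tau)$.
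\end{cor}

\begin{proof}
The carriers are distinct, since $\pi$ is injective on simplices. The
left-hand side of~\eqref{eqtrans} is at most~$b$. In the second case the
intersection contains~$A_\tau$, so it is at most $b-\dim\tau$. Divide
by~$s$ and take integral parts.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completing a projection to a ramified covering}\label{serc}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Suppose now that $K$ is a rectilinear complex in $\R^b\times\R^m$ whose
projection $\pi\colon K\ra\R^b$ is generic. For a subset $Z$ of
$\R^b\times\R^m$, write $Z_z=\{x\mid(z,x)\in Z\}$. The finite sets~$K_z$
do not vary continuously with~$z$. We add points to them so that they
do, using an extra coordinate to tell the added points from the
original ones.

\begin{prop}\label{prcover}
There are a locally finite rectilinear triangulation of~$\R^b$ and, for
each $z\in\R^b$, an unordered $\mu$-tuple $D(z)$ of points of
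$\R^m\times[0,1]$, repetitions allowed, such that
\begin{enumerate}
\item on each closed simplex, $D$ is given by $\mu$ affine maps,
\item $K_z=\{q\mid(q,0)\text{ occurs in }D(z)\}$ for all~$z$, and
\item outside a compact set, $D(z)$ consists of $\mu$ copies of $(0,1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a locally finite triangulation~$T$ of~$\R^b$ and a
subdivision~$K'$ of~$K$ for which $\pi\colon K'\ra T$ is simplicial. A
simplex~$\alpha$ of~$K'$ maps isomorphically onto~$\pi(\alpha)$, and we
say that it lies \emph{over}~$\pi(\alpha)$. Let $w(\alpha)$ be the
weight in~$K$ of its interior points. We also admit the empty simplex,
of weight~$\mu$, lying over the empty simplex of~$T$.

The required triangulation is the barycentric subdivision of~$T$. Let
$t_\sigma(z)$, for nonempty $\sigma\in T$, be its barycentric
coordinate functions. For a nonempty simplex~$\beta$ of~$K'$, let
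$x_\beta\in\R^m$ be the second component of its barycenter. Put
$$
d_\alpha(z)=\Bigl(\sum_\beta t_{\pi(\beta)}(z)\,x_\beta,\
1-\sum_\beta t_{\pi(\beta)}(z)\Bigr)\in\R^m\times[0,1],
$$
where $\beta$ runs through the nonempty faces of~$\alpha$. In
particular $d_\emptyset=(0,1)$.

A closed simplex~$\Delta$ of the barycentric subdivision corresponds to
a chain $\emptyset=\sigma_{-1}<\sigma_0<\dots<\sigma_j$ in~$T$. The
simplices of~$K'$ over the members of this chain form a tree with
root~$\emptyset$: the parent of a simplex over~$\sigma_i$ is its face
over~$\sigma_{i-1}$. For $\alpha$ in this tree put
$$
\nu_\Delta(\alpha)=w(\alpha)-\sum_{\alpha'\text{ a child of }\alpha}w(\alpha').
$$
Corollary~\ref{corw}, applied over an interior point of the next member
of the chain, shows that $\nu_\Delta(\alpha)\geq0$. The sum of these
numbers telescopes to~$\mu$. For $z\in\Delta$, let $D_\Delta(z)$ consist
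of the points~$d_\alpha(z)$, each taken $\nu_\Delta(\alpha)$ times.

Let $\Delta'$ be the face of~$\Delta$ obtained by omitting~$\sigma_i$.
On~$\Delta'$ we have $t_{\sigma_i}=0$. So if $\alpha$ lies
over~$\sigma_{i-1}$, then $d_\alpha=d_{\alpha'}$ on~$\Delta'$ for each
child~$\alpha'$ of~$\alpha$. Moreover
$$
\nu_\Delta(\alpha)+\sum_{\alpha'\text{ a child of }\alpha}\nu_\Delta(\alpha')
=\nu_{\Delta'}(\alpha),
$$
and the other multiplicities do not change. Hence
$D_\Delta=D_{\Delta'}$ on~$\Delta'$. The $D_\Delta$ thus define a
map~$D$ satisfying~(1).

Let $z$ be interior to~$\Delta$. If $\alpha$ lies over~$\sigma_i$, the
last coordinate of~$d_\alpha(z)$ is
$t_{\sigma_{i+1}}(z)+\dots+t_{\sigma_j}(z)$, which vanishes exactly when
$i=j$. In that case $\nu_\Delta(\alpha)=w(\alpha)\geq1$, and the first
component of~$d_\alpha(z)$ is the point of~$\alpha_z$. This proves~(2).
If no nonempty~$\sigma_i$ lies in~$\pi(K)$, the tree is reduced to its
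root. This proves~(3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equations of low degree}\label{seeq}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $H$, $M$, $n$, $e$ and $r$ are as in
Theorem~\ref{thdiff}. The inequalities there force $n\geq14$ and
$r\geq11$. Put
$$
k=n-r,\quad s=\lceil\sqrt{2en}\,\rceil,\quad b=k+s,\quad
m=r-s+e,\quad \mu=\lfloor b/s\rfloor.
$$
Then $b+m=n+e$. We have $s<r/2+1<r$, so that $b<n$ and $m>r/2$. Also
$2e\mu\leq2en/s\leq r/2$. In particular,
\begin{equation}\label{eqfano}
m-e\geq1\qquad\text{and}\qquad 2e\mu\leq m.
\end{equation}
We write points of $\R^{n+e}=\R^b\times\R^m$ as $(z,x)$, and call a map
\emph{vertical} if it preserves~$z$. A function has \emph{low degree} if
it is a polynomial of degree at most~$2\mu$ in~$x$ whose coefficients
are functions of~$z$.

\begin{thm}\label{theq}
There are functions $f_1,\dots,f_e$ of low degree with smooth
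coefficients such that
\begin{enumerate}
\item for $z$ outside a compact set, the coefficients are constant and
$f_e>0$,
\item the part of~$f_e$ of degree~$2\mu$ is $(\mu+1)|x|^{2\mu}$, and
\item $0$ is a regular value of $(f_1,\dots,f_e)$, and its preimage is
diffeomorphic to~$M$.
\end{enumerate}
\end{thm}

The first $e-1$ equations will define a copy of~$H$ near a spine. The
last will cut out the boundary of a neighborhood of that spine.

Embeddings of complexes are meant in the sense of Whitehead: they are
injective, $C^1$ on each simplex, and have injective differential on
the star of each point. We use two facts from \cite[Th.~8.8 and
9.6]{Mun}. Being an embedding is an open condition in the piecewise
$C^1$ topology. An embedding in Euclidean space can be approximated in
that topology by maps that are affine on the simplices of a
subdivision.

\begin{lem}\label{lespine}
After changing the embedding of~$H$, we may assume that its normal
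bundle is trivial, that $H\ra\R^b$ is a submersion, and that there are
\begin{enumerate}
\item a finite rectilinear complex $K\subset\R^b\times\R^m$ of dimension
at most~$k$ whose projection to~$\R^b$ is generic, and
\item a smooth vertical map~$\rho$ from a neighborhood of~$K$ to the
interior of~$H$ such that $\rho|_K\colon K\ra H$ is an embedding and a
simple homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
As $(H,M)$ is $r$-connected and $r\leq\dim H-4$, the manifold~$H$ has a
handle decomposition on~$M$ without handles of index at
most~$r$~\cite{Wall}. The handles of the dual decomposition have index
at most~$k$. Thus, in a smooth triangulation, $H$ collapses onto a
complex~$K$ of dimension at most~$k$ in its interior.

Add an open collar to~$H$. The normal framing lifts the Gauss map to
the Stiefel manifold of $(e-1)$-frames in~$\R^{n+e}$, which is
$n$-connected. So the Gauss map is homotopic to any constant map.
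Gromov's theorem on directed embeddings states that if the Gauss map of
an embedded open manifold can be deformed into an open subset of the
Grassmannian, then the embedding is isotopic to one whose Gauss map
takes values in that subset \cite[Th.~4.5.1]{EM}. Applied to the set of
planes that surject onto~$\R^b$, it makes $H\ra\R^b$ a submersion.

Let $\rho$ be the nearest point retraction in each fiber, defined near
the interior of~$H$. Replace the inclusion of~$K$ by a close piecewise
affine approximation, and move the vertices slightly so that
Lemma~\ref{legen} applies. Its composite with~$\rho$ is close to the
original inclusion, and is therefore an embedding homotopic to it.
\end{proof}

We need the interpolation of Kergin \cite{Ker,Mic}. To a smooth
function~$h$ on~$\R^m$ and points $a_0,\dots,a_N$, not necessarily
distinct, it assigns the polynomial
$$
\sum_{j=0}^N\int_{\Sigma_j}
D^jh\Bigl(\sum_{i=0}^j\theta_ia_i\Bigr)(x-a_0,\dots,x-a_{j-1})\,d\theta
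$$
of degree at most~$N$, where $\Sigma_j$ is the standard simplex with
volume~$1/j!$. This polynomial does not depend on the order of the
points. At a point that occurs at least twice, it has the same value
and the same differential as~$h$.

\begin{lem}\label{leg}
There are polynomials $g=(g_1,\dots,g_{e-1})$ in $(z,x)$ of low degree,
an open set $\Omega\subset\R^b\times\R^m$, and an open neighborhood~$O$
of~$\rho(K)$ in the interior of~$H$, such that $\partial_xg$ is
surjective on~$\Omega$ and $H'=\Omega\cap\{g=0\}$ is vertically
diffeomorphic to~$O$.
\end{lem}

\begin{proof}
We may assume $e>1$. Since the normal bundle is trivial, there is a
smooth map $h\colon\R^b\times\R^m\ra\R^{e-1}$ that vanishes on~$H$ and
is submersive along~$H$. Since $H\ra\R^b$ is a submersion,
$\partial_xh$ is surjective along~$H$. Let $(z,x)\mapsto(z,\psi(z,x))$
be a smooth map, defined everywhere, that agrees with~$\rho$ near~$K$.

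Let $D$ be given by Proposition~\ref{prcover}. Let $g^0(z,\cdot)$ be the
Kergin interpolant of $h(z,\cdot)$ at the points $\psi(z,q)$, for
$(q,c)$ in~$D(z)$, each taken twice. It has degree less than~$2\mu$, and
its coefficients are continuous by~\ref{prcover}(1).
By~\ref{prcover}(2), we have $g^0=0$ and $\partial_xg^0=\partial_xh$
on~$\rho(K)$.

Choose a right inverse~$N_p$ of~$\partial_xh(p)$ depending smoothly on
$p\in H$. The map $(p,v)\mapsto p+(0,N_pv)$, with $v\in\R^{e-1}$ small,
gives tubular coordinates near~$\rho(K)$. In these coordinates
$g^0(p,0)=0$ and $\partial_vg^0(p,0)=\mathrm{id}$ for $p\in\rho(K)$. We
can therefore choose $\delta>0$, and then a relatively compact
neighborhood~$O$ of~$\rho(K)$, such that
$$
\|\partial_vg^0(p,v)-\mathrm{id}\|<\tfrac12,\qquad
|g^0(p,0)|<\tfrac\delta2\qquad
\text{for $p\in\overline O$, $|v|\leq\delta$}.
$$
These inequalities involve no derivative in~$z$. They persist for the
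map~$g$ obtained by replacing the coefficients of~$g^0$ by polynomials
that are uniformly close to them on a large ball. For $p\in O$, the map
$v\mapsto v-g(p,v)$ is then a contraction of the ball $|v|\leq\delta$
into its interior. So $g(p,\cdot)$ has exactly one zero in that ball,
and the zero depends smoothly on~$p$. Take
$\Omega=\{p\in O,\ |v|<\delta\}$.
\end{proof}

Compose $\rho$ with the diffeomorphism $O\ra H'$. Approximate the result
near~$K$, in the $C^1$ topology, by a vertical polynomial map, and
follow it by the fiberwise nearest point retraction onto~$H'$. Near a
compact subset of~$H'$ this retraction is smooth and semialgebraic.
Using a $C^1$ semialgebraic cutoff function away from~$K$, we obtain a
$C^1$ semialgebraic map
$$
\Phi(z,x)=(z,\varphi(z,x)),
$$
defined everywhere, that embeds~$K$ in~$H'$. The composite
$K\ra H'\cong O\subset H$ is homotopic to~$\rho|_K$. Put $L=\Phi(K)$,
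fix a unit vector $u\in\R^m$, and define
\begin{equation}\label{eqF}
F(z,x)=\sum_{l=0}^{\mu}\ \prod_{(q,c)\in D(z)}
\bigl|x-\varphi(z,q)-lc\,u\bigr|^2 .
\end{equation}
This is a continuous nonnegative semialgebraic function of low degree,
with leading part $(\mu+1)|x|^{2\mu}$. It does not depend on~$z$ outside
a compact set. Over each closed simplex~$\Delta$ of the triangulation of
Proposition~\ref{prcover}, it agrees with a $C^1$ semialgebraic
function~$F_\Delta$ defined on all of $\R^b\times\R^m$.

\begin{lem}\label{leF}
The zero set of~$F$ is~$L$. The sets $\{F\leq\varepsilon\}$, for small
$\varepsilon>0$, form a basis of compact neighborhoods of~$L$.
\end{lem}

\begin{proof}
The factors with $c=0$ occur in each of the $\mu+1$ products, and their
zeros are exactly the points of~$L_z$. If $x\notin L_z$, a
member~$(q,c)$ of~$D(z)$ can give a vanishing factor for at most one
value of~$l$. There are only $\mu$ members, so some product is nonzero.
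For the second assertion, note that $F\ra\infty$ as $|x|\ra\infty$,
uniformly in~$z$, and that $F$ has a positive lower bound for $z$
outside a compact set.
\end{proof}

For small $\varepsilon>0$, the set
$R_\varepsilon=\{g=0,\ F\leq\varepsilon\}$ is thus a compact
semialgebraic neighborhood of~$L$ in~$H'$. As in the study of
neighborhoods of algebraic sets~\cite{Dur}, its topology can be read
from a triangulation. A continuous semialgebraic function on a compact
semialgebraic set is affine on the simplices of a suitable
triangulation~\cite{Shi}. Apply this to~$F$ on some
$R_{\varepsilon_0}$. If $\varepsilon$ is less than all the positive
values of~$F$ at vertices, then
\begin{equation}\label{eqreg}
R_\varepsilon\text{ collapses onto }L,\qquad
R_\varepsilon\setminus L\cong
\{g=0,\ F=\varepsilon\}\times(0,\varepsilon].
\end{equation}

\begin{lem}\label{lesmooth}
Let $\varepsilon>0$ be small. Let $F'$ be the convolution of~$F$, in the
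variable~$z$, with a smooth probability density supported sufficiently
close to~$0$. Then $R=\{g=0,\ F'\leq\varepsilon\}$ is a compact subset
of~$H'$, and $\varepsilon$ is a regular value of~$F'|_{H'}$. Moreover,
there is a homeomorphism $R_\varepsilon\ra R$ that is the identity
near~$L$.
\end{lem}

\begin{proof}
As $H'\ra\R^b$ is a submersion, the preimages of the open simplices
of~$\R^b$ stratify~$H'$ by manifolds. Finitely many strata
meet~$R_{\varepsilon_0}$. On each of them $F$ is $C^1$ and
semialgebraic, so it has finitely many critical values
below~$\varepsilon_0$. Take $\varepsilon$ smaller than all the positive
ones.

Let $p=(z,x)\in H'$ with $F(p)=\varepsilon$. There is a vector tangent to
the stratum of~$p$ on which $dF$ is positive. All the functions
$F_\Delta$ with $z\in\Delta$ agree on that stratum, so all their
differentials are positive on this vector. By a partition of unity we
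get a smooth vector field~$\xi$ on~$H'$ and a small $\eta>0$ such that
$$
dF_\Delta(\xi(p))>0\quad\text{whenever $p=(z,x)\in B$ and $z\in\Delta$},
$$
where $B$ is the compact band $H'\cap\{|F-\varepsilon|\leq\eta\}$.

The differential $dF'(z,x)$ is an average of differentials
$dF_\Delta(z',x)$ with $z'\in\Delta$ close to~$z$. By compactness,
$dF'(\xi)>0$ on~$B$ once the support of the density is small enough.
The coefficients of~$F'$ are uniformly close to those of~$F$, and the
leading parts are equal. So we may also assume that
$$
\{F\leq\varepsilon-\eta\}\subset\{F'<\varepsilon\},\qquad
\{F'\leq\varepsilon\}\subset\{F<\varepsilon+\eta\}.
$$
This gives the first two assertions. In~$B$, both $F$ and~$F'$ increase
at a positive rate along the trajectories of~$\xi$. Each trajectory
therefore meets each of the levels $F=\varepsilon$ and $F'=\varepsilon$
exactly once. Rescaling the trajectories gives the homeomorphism.
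\end{proof}

\begin{proof}[Proof of Theorem~\ref{theq}]
We first show that $\partial R$ is diffeomorphic to~$M$. Using
$H'\cong O$, regard $R$ as a submanifold of the interior of~$H$.
Homeomorphisms of compact polyhedra are simple homotopy
equivalences~\cite{Cha}. Hence $L\subset H$ is a simple homotopy
equivalence by Lemma~\ref{lespine}, and so is $L\subset R$
by~\eqref{eqreg} and Lemma~\ref{lesmooth}. The same then holds for
$R\subset H$.

Let $C$ be the closure of $H\setminus R$. By~\eqref{eqreg}, the
inclusions $\partial R\subset R\setminus L$ and $C\subset H\setminus L$
are homotopy equivalences. The codimension of~$L$ is at least
$r+1\geq3$. By general position, $\partial R$ and~$C$ are connected and
their fundamental groups map isomorphically onto~$\pi_1(H)$. The same is
true of~$M$ by hypothesis. By excision in the universal coverings,
$\partial R\subset C$ is a simple homotopy equivalence. By Poincar\'e
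duality, $M\subset C$ is a homotopy equivalence. The $s$-cobordism
theorem now gives $\partial R\cong M$.

Put $f_e=F'-\varepsilon$. It is positive for $z$ outside some ball.
Put $f_i=\chi(z)g_i$ for $i<e$, where $\chi$ is smooth, has compact
support, and equals~$1$ near the closure of that ball. The common zero
set is~$\partial R$, and conditions (1), (2) and (3) hold.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebraic models}\label{seam}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~\ref{thdiff}]
Let $f_1,\dots,f_e$ be given by Theorem~\ref{theq}. Their coefficients
extend smoothly to $S^b=\R^b\cup\{\infty\}$. Homogenize each~$f_i$ to a
form of degree~$2\mu$ in $m+1$ variables. By~\ref{theq}(1) and~(2), the
last form has no real zero over $z=\infty$ and none on the hyperplane at
infinity. So the $e$ forms cut out, transversally, a copy of~$M$ in the
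compact manifold $S^b\times\pp^m(\R)$.

Let $Q\subset\pp^{b+1}$ be the quadric with real locus~$S^b$.
Approximate all the coefficients, in the $C^1$ topology, by
restrictions of polynomials on~$\R^{b+1}$ of degree at most~$a$, for
some $a\geq1$. We obtain $e$ real sections of the very ample line bundle
$\mathcal O(a,2\mu)$ on $Q\times\pp^m$. Let $X$ be their common zero
scheme. By transversality $X(\R)$ is diffeomorphic to~$M$, and this
remains true after a small real perturbation of the sections. By
Bertini's theorem we may thus assume that $X$ is smooth and
geometrically connected of dimension~$n$, and that the general fiber of
$X\ra Q$ is a smooth complete intersection of $e$ hypersurfaces of
degree~$2\mu$ in~$\pp^m$.

By~\eqref{eqfano}, this fiber has positive dimension and its
anticanonical bundle $\mathcal O(m+1-2e\mu)$ is ample. Fano manifolds
are rationally connected \cite{Cam,KMM}. A complex projective variety
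that dominates a rationally connected one, with rationally connected
general fiber, is itself rationally connected~\cite{GHS}. As $Q$ is
rational, $X$ is rationally connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corhyp}]
We have $r\leq n-3$ since $n\geq14$. In case~(1), let $H$ be the compact
domain bounded by the hypersurface. It is $r$-connected by the theorems
of van Kampen and Mayer--Vietoris, so $(H,\partial H)$ is $r$-connected.
In case~(2), let $H$ be the regular neighborhood. The polyhedron has
codimension at least~$r+1$, so $(H,\partial H)$ is $r$-connected by
general position. In both cases Theorem~\ref{thdiff} applies with~$e=1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Realization of rational homotopy types}\label{serh}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $Y\ra P_rY$ for the $r$-th Postnikov section of a space~$Y$. It
induces isomorphisms on~$\pi_i$ for $i\leq r$, and $\pi_i(P_rY)=0$ for
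$i>r$.

\begin{thm}\label{thpost}
Let $Y$ be a simply connected finite complex such that $H^*(Y;\Q)$ is a
split Poincar\'e duality algebra of formal dimension~$n$. Suppose that
$$
H_n(Y;\Q)\ra H_n(P_rY;\Q)
$$
is zero for some integer~$r$ with $\sqrt{32n}\leq r\leq n/2-3$. Then
there is a smooth projective rationally connected real variety~$X$ of
dimension~$n$ such that $X(\R)$ is simply connected and admits a
rational homotopy equivalence $X(\R)\ra Y$.
\end{thm}

We shall find a manifold in the rational homotopy type of~$Y$ to which
Theorem~\ref{thdiff} applies with~$e=4$. Below, a \emph{framed} manifold
is one with a stable trivialization of its tangent bundle. The first
lemma is the rational surgery of Sullivan and Barge \cite{Sul,Bar}. We
recall the argument because we need a bound on the indices of the
handles. For the facts of surgery theory it uses, see~\cite{Bro}.

\begin{lem}\label{lesurg}
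Let $Y$ and $n$ be as in Theorem~\ref{thpost}, and put
$j=\lfloor n/2\rfloor$. Let $N$ be a closed framed $n$-manifold and let
$f\colon N\ra Y$ satisfy $f_*[N]\neq0$ in $H_n(Y;\Q)$. By framed
surgeries over~$Y$ on spheres of dimension at most~$j$, one can turn~$f$
into a rational homotopy equivalence that induces isomorphisms
on~$\pi_i$ for $i\leq j-2$.
\end{lem}

\begin{proof}
By surgery below the middle dimension we make~$f$ $j$-connected. The map
$f_*$ is surjective in rational homology, and its kernels
$\mathcal K_i\subset H_i(N;\Q)$ satisfy Poincar\'e duality. They vanish
for $i<j$, so it suffices to kill~$\mathcal K_j$. By the rational
Hurewicz theorem, every element of~$\mathcal K_j$ has a nonzero multiple
that comes from~$\pi_{j+1}(f)$.

Suppose $\mathcal K_j\neq0$. If $n$ is odd, general position allows
framed surgery on any element of~$\pi_{j+1}(f)$. If $n=2j$ with $j$ odd,
the obstruction is a self-intersection number modulo~$2$, which vanishes
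on even multiples. If $j$ is even and $n=2j$, the intersection form
of~$N$ is unimodular and has signature zero, since $N$ is framed. It is
therefore hyperbolic over~$\Q$. It is the orthogonal sum of the form
on~$\mathcal K_j$ and a nonzero multiple of the form of~$Y$. By Witt
cancellation $\mathcal K_j$ is hyperbolic, and the obstruction vanishes
on isotropic classes.

In each case we can do framed surgery on a $j$-sphere whose class
in~$\mathcal K_j$ is nonzero. That class has a rational dual. Hence the
surgery lowers $\dim\mathcal K_j$ and does not change $H_i(N;\Q)$ for
$i<j$. Nor does it change $\pi_i(N)$ for $i\leq j-2$. We conclude by
induction.
\end{proof}

\begin{lem}\label{leemb}
Let $A\subset\R^{q-1}$, $q\geq3$, be a compact submanifold with
trivialized normal bundle. Let $A'$ be obtained from~$A$ by attaching
handles of index less than~$q/2$, and suppose that the induced framing
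of~$A$ extends to~$A'$. Then $A'$ embeds in~$\R^q$ with trivial normal
bundle.
\end{lem}

\begin{proof}
Place $A$ in $\R^{q-1}\times\{0\}$. Extend this embedding over an outer
collar of~$\partial A$, bending the collar into the open upper
half-space. The pair $(A',A)$ has relative homotopy dimension less
than~$q/2$. So the framing gives a trivialization of
$TA'\oplus\R^{q-\dim A}$ that extends the one defined by the embedding.
The codimension is positive. By the relative immersion theorem of
Hirsch~\cite{Hir}, the embedding extends to an immersion of~$A'$ with
trivial normal bundle that maps $A'\setminus A$ into the open upper
half-space.

Choose a Morse function on the closure of $A'\setminus A$ corresponding
to the handles, and let $S$ be the union of its descending manifolds.
They have dimension less than~$q/2$. After a small perturbation the
immersion is injective on~$S$, by general position. It is still an
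embedding near~$A$, and it still maps the rest of~$A'$ away from the
image of~$A$. Thus it is injective on the compact set $A\cup S$, and so
embeds a neighborhood of that set. The gradient flow pushes $A'$ into
any such neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thpost}]
Put $P=P_rY$. The suspensions $\Sigma Y$ and $\Sigma P$ are rationally
wedges of spheres \cite[Th.~24.5]{FHT}. Their rational Hurewicz maps are
therefore surjective, with kernels spanned by Whitehead products. Choose
$\alpha\in\pi_{n+1}(\Sigma Y)$ with nonzero rational Hurewicz image. By
hypothesis its image in $\pi_{n+1}(\Sigma P)\otimes\Q$ is a sum of
Whitehead products, and suspension kills these. After replacing~$\alpha$
by a multiple, we may assume that $\Sigma\alpha$ maps to zero
in~$\pi_{n+2}(\Sigma^2P)$.

The Thom space of the trivial plane bundle over~$Y$ is
$\Sigma^2Y\vee S^2$ up to homotopy, naturally in the pointed space~$Y$.
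The Pontryagin--Thom construction turns $\Sigma\alpha$ into a normally
framed closed $n$-manifold $N\subset\R^{n+2}$ and a map $f\colon N\ra Y$
with $f_*[N]\neq0$ rationally. It turns the null-homotopy into a
normally framed compact $(n+1)$-manifold $H_0\subset\R^{n+3}$ with
boundary~$N$, and an extension $H_0\ra P$ of the map $N\ra P$.

Apply Lemma~\ref{lesurg} to get a rational homotopy equivalence
$M\ra Y$, with $M$ simply connected. As $r\leq\lfloor n/2\rfloor-2$, the
map $M\ra P$ induces isomorphisms on~$\pi_i$ for $i\leq r$. Let $H_1$ be
the union of~$H_0$ and the trace of the surgeries. It is framed, it has
boundary~$M$, and it maps to~$P$.

Now do framed surgeries over~$P$ in the interior of~$H_1$, on spheres of
dimension $i=0,1,\dots,r$ in turn. They first make the manifold
connected, and then kill the kernel of the map to~$\pi_i(P)$. This is
possible because $2r<n+1$. Call the result~$H$. For $i\leq r$ the map
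$\pi_i(H)\ra\pi_i(P)$ is injective, and its composite with
$\pi_i(M)\ra\pi_i(H)$ is bijective. Hence $\pi_i(M)\cong\pi_i(H)$ for
$i\leq r$, and $(H,M)$ is $r$-connected.

Let $A'$ be the trace of these interior surgeries, that is,
$H_1\times[0,1]$ with handles of index at most~$r+1$ attached along
$H_1\times\{1\}$. After rounding corners, $A'$ is obtained from
$A=H_0\times[0,1]$ by attaching handles of index at most $n/2+1$, and
the framing extends over them. One of the two normal vector fields
of~$H_0$ embeds~$A$ in~$\R^{n+3}$, and the other trivializes its normal
bundle. By Lemma~\ref{leemb}, $A'$ embeds in~$\R^{n+4}$ with trivial
normal bundle. So does~$H$, which is a codimension zero submanifold
of~$\partial A'$.

Theorem~\ref{thdiff} now applies with $e=4$, and yields a rationally
connected variety with real locus~$M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
A unimodular form of signature zero is hyperbolic over~$\Q$. It is thus
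enough to treat a simply connected finite complex~$Y$ whose rational
cohomology is a split Poincar\'e duality algebra of formal
dimension~$n$, vanishing in positive degrees up to~$6\sqrt n$.

If $n\leq144$, then $6\sqrt n\geq n/2$, and $Y$ is a rational homology
sphere. There is then a rational homotopy equivalence $S^n\ra Y$, and we
take a quadric. If $n\geq145$, the integer $r=\lceil\sqrt{32n}\,\rceil$
satisfies $r\leq6\sqrt n$ and $r\leq n/2-3$. The groups $\pi_i(Y)$ are
finite for $i\leq r$, so $P_rY$ is rationally acyclic.
Theorem~\ref{thpost} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coralg}]
Since $t$ is odd, the rescaled algebra is again a split graded
commutative Poincar\'e duality algebra. Its formal dimension is $n=td$.
It is the rational cohomology of a simply connected finite
complex~\cite{Sul}. It vanishes in positive degrees up to~$t-1$, and
$(t-1)^2\geq36td$. The preceding proof applies to this complex.
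\end{proof}

\begin{rem}
The equation $x_1^2+x_2^2=f(z)$ cannot produce all these examples. Its
real locus is $\partial(W\times D^2)$, where $W=\{f\geq0\}$. Squaring in
the disc $D^2\subset\C$ defines a self-map of degree~$2$ of that
manifold. On the other hand, take for~$A$ the algebra
$\Q\oplus U\oplus U^*\oplus\Q$, in degrees $0,2,4,6$, defined by a smooth
cubic form on~$U$ without nontrivial projective symmetries. Any
automorphism of~$A$ acts on~$U$ by a rational scalar, and on the top
degree by the cube of that scalar. So the real loci that
Corollary~\ref{coralg} attaches to~$A$ have no self-map of degree~$2$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ath} C.~A. Athanasiadis, The largest intersection lattice of a
discriminantal arrangement, \textit{Beitr\"age Algebra Geom.}
\textbf{40} (1999), 283--289.

\bibitem{Ban} J. Banecki, Optimal embedding dimension in the
Nash--Tognoli theorem, arXiv:2605.22928.

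\bibitem{Bar} J. Barge, Structures diff\'erentiables sur les types
d'homotopie rationnelle simplement connexes, \textit{Ann. Sci. \'Ecole
Norm. Sup.} \textbf{9} (1976), 469--501.

\bibitem{BB} M. Bayer, K. Brandt, Discriminantal arrangements, fiber
polytopes and formality, \textit{J. Algebraic Combin.} \textbf{6}
(1997), 229--246.

\bibitem{Bro} W. Browder, \textit{Surgery on simply-connected
manifolds}, Springer, 1972.

\bibitem{Cam} F. Campana, Connexit\'e rationnelle des vari\'et\'es de
Fano, \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{25} (1992),
539--545.

\bibitem{CM} F. Catanese, F. Mangolte, Real singular Del Pezzo surfaces
and 3-folds fibred by rational curves,~I, \textit{Michigan Math. J.}
\textbf{56} (2008), 357--373.

\bibitem{Cha} T.~A. Chapman, Topological invariance of Whitehead
torsion, \textit{Amer. J. Math.} \textbf{96} (1974), 488--497.

\bibitem{Com} A. Comessatti, Sulla connessione delle superficie
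razionali reali, \textit{Annali di Mat.} \textbf{23} (1914), 215--283.

\bibitem{Dur} A. Durfee, Neighborhoods of algebraic sets, \textit{Trans.
Amer. Math. Soc.} \textbf{276} (1983), 517--530.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \textit{Introduction to the
$h$-principle}, Amer. Math. Soc., 2002.

\bibitem{FHT} Y. F\'elix, S. Halperin, J.-C. Thomas, \textit{Rational
homotopy theory}, Springer, 2001.

\bibitem{GHS} T. Graber, J. Harris, J. Starr, Families of rationally
connected varieties, \textit{J. Amer. Math. Soc.} \textbf{16} (2003),
57--67.

\bibitem{Hir} M. Hirsch, Immersions of manifolds, \textit{Trans. Amer.
Math. Soc.} \textbf{93} (1959), 242--276.

\bibitem{HM1} J. Huisman, F. Mangolte, Every orientable Seifert
3-manifold is a real component of a uniruled algebraic variety,
\textit{Topology} \textbf{44} (2005), 63--71.

\bibitem{HM2} J. Huisman, F. Mangolte, Every connected sum of lens
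spaces is a real component of a uniruled algebraic variety,
arXiv:math/0412159.

\bibitem{Ker} P. Kergin, A natural interpolation of $C^K$ functions,
\textit{J. Approx. Theory} \textbf{29} (1980), 278--293.

\bibitem{Kh} V. Kharlamov, Vari\'et\'es de Fano r\'eelles (d'apr\`es
C.~Viterbo), S\'eminaire Bourbaki, \textit{Ast\'erisque} \textbf{276}
(2002), 189--206.

\bibitem{Ko} J. Koll\'ar, The topology of real algebraic varieties,
\textit{Current developments in mathematics, 2000}, Int. Press, 2001,
197--231.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, Rational connectedness
and boundedness of Fano manifolds, \textit{J. Differential Geom.}
\textbf{36} (1992), 765--779.

\bibitem{Man} F. Mangolte, Topologie des vari\'et\'es alg\'ebriques
r\'eelles de dimension~3, arXiv:1306.0234.

\bibitem{MW} F. Mangolte, J.-Y. Welschinger, Do uniruled six-manifolds
contain Sol Lagrangian submanifolds?, arXiv:1001.2927.

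\bibitem{Mic} C.~A. Micchelli, A constructive approach to Kergin
interpolation in $\R^k$, \textit{Rocky Mountain J. Math.} \textbf{10}
(1980), 485--497.

\bibitem{Mun} J. Munkres, \textit{Elementary differential topology},
Princeton Univ. Press, 1966.

\bibitem{Nash} J. Nash, Real algebraic manifolds, \textit{Ann. of Math.}
\textbf{56} (1952), 405--421.

\bibitem{Shi} M. Shiota, \textit{Geometry of subanalytic and
semialgebraic sets}, Birkh\"auser, 1997.

\bibitem{Sul} D. Sullivan, Infinitesimal computations in topology,
\textit{Publ. Math. IH\'ES} \textbf{47} (1977), 269--331.

\bibitem{Tog} A. Tognoli, Su una congettura di Nash, \textit{Ann. Scuola
Norm. Sup. Pisa} \textbf{27} (1973), 167--185.

\bibitem{Wall} C.~T.~C. Wall, Geometrical connectivity~I, \textit{J.
London Math. Soc.} (2) \textbf{3} (1971), 597--604.

\end{thebibliography}

\end{document}
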